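\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{ex}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}

\begin{document}
\title[Immersed hypersurfaces that bound]{Immersed hypersurfaces that bound in manifolds of nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed immersed hypersurface in a complete $(n+1)$-manifold of nonnegative sectional curvature bounds a compact immersed manifold if it has more than $(n+1)/2$ positive principal curvatures at each point. This was proved by Gromov in Euclidean space, and by Eschenburg when all principal curvatures are positive. Examples show that the threshold is optimal in every dimension. The theorem follows from a criterion valid in any complete manifold: a closed immersed hypersurface bounds if its inner double normals have Morse index at least two. The bounding manifold is built from the solution of a quadratic differential system on spaces of paths. The criterion also applies to partially pseudoconvex hypersurfaces in K\"ahler manifolds.
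\end{abstract}
\maketitle

\section{Introduction}

A basic question about a closed immersed hypersurface is whether it is the boundary of an immersed domain. In 1897, Hadamard~\cite{H} showed that a closed surface of positive curvature in $\mathbb R^3$ encloses a convex body. Following an idea of Gromov, Eschenburg~\cite{E} proved that in a complete manifold of nonnegative sectional curvature and dimension at least three, a closed immersed hypersurface with positive principal curvatures bounds an immersed disk.

In Euclidean space much less convexity is needed. Gromov~\cite[\S$\frac12$]{G} showed that a closed hypersurface immersed in $\mathbb R^{n+1}$ bounds an immersed manifold if more than $(n+1)/2$ of its principal curvatures are positive at each point. For two-convex hypersurfaces, Huisken--Sinestrari~\cite{HS} obtained immersed handlebodies by mean curvature flow with surgery. Recently, Yau--You--Zhang~\cite{YYZ} treated hypersurfaces with nonnegative first Newton transformation and deduced that a closed immersed Euclidean hypersurface of constant scalar curvature is a round sphere. For the topology of partially convex domains that are already given, see Sha~\cite{Sha} and Wu~\cite{Wu}.

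The theorems of Gromov and Eschenburg suggest asking whether Gromov's hypothesis suffices in every manifold of nonnegative curvature. To our knowledge this has been open, even in the round sphere. We show that the answer is yes.

Throughout, $X$ is a complete Riemannian manifold of dimension $n+1$ without boundary, $f:M\to X$ is a smooth immersion of a closed connected $n$-manifold, and $\nu$ is a unit normal field along $f$. Principal curvatures are taken with respect to $\nu$, so that they are positive for a Euclidean sphere with its inward normal. A \emph{filling} of $M$ is a complete connected Riemannian manifold $\Omega$ with $\p\Omega=M$, together with a local isometry $F:\Omega\to X$ that extends $f$ and sends the inward unit normal to $\nu$.

\begin{THM}\label{th:main}
Suppose that $X$ has nonnegative sectional curvature and that $M$ has more than $(n+1)/2$ positive principal curvatures at each point. Then $M$ has a compact filling, and the filling is unique. If $X$ has positive sectional curvature, it suffices that more than $(n+1)/2$ principal curvatures be nonnegative.
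\end{THM}

For every $n$ there are hypersurfaces in nonnegatively curved manifolds that have $\lfloor (n+1)/2\rfloor$ positive principal curvatures and no filling (Example~\ref{ex:sharp}). Hence the threshold is optimal.

Theorem~\ref{th:main} follows from a statement with no curvature assumption. An \emph{inner double normal} of $M$ is a pair $p,p'\in M$ together with a unit speed geodesic $\gamma:[0,\ell]\to X$, $\ell>0$, from $f(p)$ to $f(p')$, such that $\gamma'(0)=\nu(p)$ and $\gamma'(\ell)=-\nu(p')$. It may cross $f(M)$ in between. Its \emph{index} is its Morse index for length among curves with both endpoints on $M$.

\begin{THM}\label{th:index}
If every inner double normal of $M$ has index at least two, then $M$ has a filling. The filling is unique up to an isometry which is the identity on $M$ and commutes with the maps to $X$.
\end{THM}

Example~\ref{ex:sharp} also shows that ``two'' cannot be replaced by ``one''.

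Neither of the earlier methods gives Theorem~\ref{th:main}. Gromov sweeps $\mathbb R^{n+1}$ by parallel hyperplanes, and a closed manifold has no convex function to take their place. Eschenburg pushes the hypersurface inward and rounds the corners that appear. At a corner where three sheets meet, however, three subspaces of slightly more than half the dimension need not have a common direction. In effect, one must decide which self-intersections of the moving hypersurface belong to the filling, and it is not clear that these decisions are consistent at triple points.

We avoid making these decisions. Suppose a filling is given, and consider the function which is $1$ on the paths from $M$ to $M$ that lift to it and $0$ on the others. When a path is pushed across the boundary, this function drops by the product of its values on the two halves of the path. This rule can be stated without the filling. We solve a smoothed form of it among \emph{real-valued} functions, where the only obstructions come from double normals of index one (Proposition~\ref{pr:m}). The filling is then obtained from the solution by a process like analytic continuation. Neither step compares more than two sheets at a time.

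The product rule is modeled on the skein relation in the cord algebra of a knot, due to Ng~\cite{Ng}, and on the description of that algebra by binormal chords in~\cite{CELN}. No result of those papers is used. Our index estimates are of the type introduced by Frankel~\cite{F}. His argument for K\"ahler manifolds gives a further application.

\begin{THM}\label{th:kahler}
Let $X$ be a complete K\"ahler manifold of complex dimension $l$ with nonnegative holomorphic bisectional curvature. If the Levi form of $M$ has more than $l/2$ positive eigenvalues at each point, then $M$ has a unique filling, which is compact. In particular, this holds for strictly pseudoconvex $M$ when $l\ge3$.
\end{THM}

Section~\ref{se:index} collects the facts we need about the index. In Section~\ref{se:chains} we solve the differential system, and in Section~\ref{se:fill} we prove Theorems~\ref{th:index} and~\ref{th:main}. The examples are in Section~\ref{se:example}, and Theorem~\ref{th:kahler} is proved in Section~\ref{se:kahler}. Appendix~\ref{se:appendix} contains a lemma on primitives of closed one-forms.

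\section{The index of inner double normals}\label{se:index}

Let $A(v,w)=-\langle\nabla_v\nu,w\rangle$ be the second fundamental form of $M$. The index of an inner double normal $\gamma$ is the index of the form
\begin{multline}\label{eq:I}
I(V)=\int_0^\ell\big(|V'|^2-\langle R(V,\gamma')\gamma',V\rangle\big)\,ds\\
-A_p(V(0),V(0))-A_{p'}(V(\ell),V(\ell))
\end{multline}
on vector fields normal to $\gamma$.

\begin{lemma}\label{le:frankel}
Under either hypothesis of Theorem~\ref{th:main}, every inner double normal has index at least two.
\end{lemma}
\begin{proof}
Let $k$ be the least integer greater than $(n+1)/2$, so that $2k-n\ge2$. The parallel fields normal to $\gamma$ form an $n$-dimensional space, which we identify with $T_pM$ and with $T_{p'}M$. It has $k$-dimensional subspaces on which $A_p$ and $A_{p'}$, respectively, are positive definite (semidefinite under the second hypothesis). By~\eqref{eq:I}, the form $I$ is negative definite on their intersection, which has dimension at least $2k-n$.
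\end{proof}

\begin{remark}
Suppose that $X$ has nonnegative curvature and that the first two elementary symmetric functions of the principal curvatures are positive. The inequality of Huang--Wu~\cite[Proposition 2.1]{HW} shows that $A$ has positive trace on every hyperplane of $TM$. Then $I$ has negative trace on every hyperplane of parallel fields, so the index is again at least two. Thus Theorem~\ref{th:index} also recovers the filling of Euclidean hypersurfaces with positive scalar curvature that is used in~\cite{YYZ}.
\end{remark}

\emph{From now until the end of the proof of Theorem~\ref{th:index}, we assume that all inner double normals have index at least two.}

Let $\pi(p,t)=\exp_{f(p)}(t\nu(p))$. Fix $\delta>0$ such that $\pi$ is a local diffeomorphism on $M\times(-2\delta,7\delta)$. We give this set the pulled back metric, so that $|\nabla t|=1$, and we identify tangent vectors by $d\pi$. Put
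\[
C=M\times(0,5\delta).
\]

\begin{lemma}\label{le:parallel}
Let $\xi,\xi'\in C$. Let $\gamma$ be a nonconstant geodesic from $\pi\xi$ to $\pi\xi'$ with initial direction $\p_t$ and final direction $-\p_t$. Then there are $c>0$ and a smooth variation $\gamma_u$ of $\gamma$, defined for small $u\in\mathbb R^2$, with
\[
L(\gamma_u)\le L(\gamma)-c|u|^2,
\]
whose endpoints move in the level sets of $t$ through $\xi$ and $\xi'$.
\end{lemma}
\begin{proof}
Extend $\gamma$ at its ends by the normal segments of lengths $t(\xi)$ and $t(\xi')$. The result is an inner double normal. Since its index is at least two, it has a two-parameter variation with endpoints on $M$ that decreases length by at least $c|u|^2$. The two ends of each varied curve lift to the collar and cross the levels $t(\xi)$ and $t(\xi')$ transversally. Cut the curve at these crossings. Since $|\nabla t|=1$, the discarded pieces have lengths at least $t(\xi)$ and $t(\xi')$.
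\end{proof}

\section{A differential system on spaces of chains}\label{se:chains}

Consider the $H^1$ curves $s:[0,1]\to X$ with $\int_0^1|s'|^2<\delta^2$. A \emph{step} is a homotopy class of such curves, where homotopies fix the endpoints and respect the energy bound. The endpoint map is a submersion on this space of curves, and the steps are the components of its fibers. Hence the steps form a smooth manifold, possibly non-Hausdorff, on which the two endpoints are local coordinates. (If the injectivity radius of $X$ exceeds $\delta$, a step is just a pair of points at distance less than $\delta$.)

By a \emph{small ball} we mean a strongly convex open ball in $X$ of diameter less than $\delta$. For $x,y$ in a small ball, $[xy]$ is the step given by the minimizing geodesic. In particular, $[xx]$ is the constant step.

For $N\ge1$, let $\cP_N$ be the set of \emph{chains}
\[
\xi\, s_1\cdots s_N\,\xi',
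\]
where $\xi,\xi'\in C$, each $s_i$ is a step from $x_{i-1}$ to $x_i$, and $x_0=\pi\xi$, $x_N=\pi\xi'$. It is a manifold with local coordinates $(\xi,x_1,\dots,x_{N-1},\xi')$. Let $\cB_N\subset\cP_N$ be the open set where $t(\xi)<\delta$ or $t(\xi')<\delta$.

The next lemma is where index at least two, as opposed to index at least one, is needed.

\begin{lemma}\label{le:exact}
Every closed one-form on $\cP_N$ that vanishes on $\cB_N$ is the differential of a unique smooth function that vanishes on $\cB_N$.
\end{lemma}
\begin{proof}
All curves representing chains in $\cP_N$ lie in one compact subset of $X$. Choose an integer $K\ge2$ such that $\delta/\sqrt K$ is less than the injectivity radius on this set. Let $Y$ be the manifold of tuples $(\xi,z_1,\dots,z_{NK-1},\xi')$, with $\xi,\xi'\in C$, $z_0=\pi\xi$ and $z_{NK}=\pi\xi'$, such that
\[
E_i:=K\sum_{j=(i-1)K+1}^{iK}d(z_{j-1},z_j)^2<\delta^2\qquad(1\le i\le N).
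\]
A point of $Y$ is a broken geodesic on $[0,N]$ whose restriction to $[i-1,i]$ has energy $E_i$. This gives a submersion $Y\to\cP_N$. For fixed endpoints, the curves of energy less than $\delta^2$ deformation retract onto the broken geodesics among them~\cite[Theorem 16.2]{M}. So the submersion is onto and has connected fibers. A primitive of a pulled back form is constant on these fibers and descends to $\cP_N$. It therefore suffices to prove the statement on $Y$, with $\cB_N$ replaced by its preimage $B$.

Write $t=t(\xi)$ and $t'=t(\xi')$, and set
\[
G=\sum_{i=1}^N\frac1{\delta^2-E_i}+\frac1{5\delta-t}+\frac1{5\delta-t'}.
\]
The sets $\{G\le c\}\setminus B$ are compact. We apply Lemma~\ref{le:primitive}. Given $y\in Y\setminus B$ with $G(y)=c$, we must show that $y$ is in the closure of $\{G<c\}$, and that $y$ has a simply connected neighborhood $U$ for which $U\cap(B\cup\{G<c\})$ is connected. We distinguish two cases.

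\textbf{Case 1}: Some vector $Z$ at $y$ satisfies $dG(Z)<0$, $dt(Z)\le0$ and $dt'(Z)\le0$. After perturbing $Z$, all three inequalities are strict. Extend $Z$ to a vector field and take a flow box $U=D\times(-r,r)$ centered at $y$ on which they hold. Choose the disk $D$ so small that $G<c$ on $D\times[r/2,r)$. The forward flow in $U$ preserves $B\cup\{G<c\}$ and carries every point into $D\times[r/2,r)$. Both requirements follow.

\textbf{Case 2}: There is no such vector. Then $y$ is a critical point of $G$ on the submanifold $Y'$ on which $t$ and $t'$ are fixed. Put $w_i=(\delta^2-E_i)^{-2}$. Varying the points $z_j$ shows that the velocity of the broken geodesic, multiplied by $w_i$ on $[i-1,i]$, has no jumps. In particular $w_i\sqrt{E_i}$ is independent of $i$. This quantity is strictly increasing in $E_i$, so the $E_i$ are equal and the curve is an unbroken geodesic $\gamma$. Varying $\xi$ and $\xi'$ in their level sets shows that its initial and final velocities are $\alpha\p_t$ and $-\alpha'\p_t$ for some real $\alpha,\alpha'$. Moving $\xi$ alone in the direction $\p_t$ changes $G$ at the rate $(5\delta-t)^{-2}-2w_1\alpha$. If $\alpha\le0$ this rate is positive, and we are in Case~1. Hence $\alpha>0$, and likewise $\alpha'>0$.

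Take the variation $\gamma_u$ of Lemma~\ref{le:parallel}, parametrized with constant speed on $[0,N]$. The points $\gamma_u(j/K)$ define $y_u\in Y'$ with $E_i(y_u)\le(L(\gamma_u)/N)^2$, with equality at $u=0$. So $G(y_u)\le c-c'|u|^2$ for some $c'>0$, and the Hessian of $G|_{Y'}$ at $y$ is negative definite on a two-plane. By the Morse lemma with parameters, there are coordinates $(u,z)$ centered at $y$, with $u\in\mathbb R^2$, in which $t$ and $t'$ depend only on $z$ and
\[
G=g(z)-|u|^2,\qquad g(0)=c.
\]
Let $U=\{|u|<r,\ |z|<r'\}$, with $r'$ so small that $g<c+r^2/4$. The set $U\cap(B\cup\{G<c\})$ contains the connected set $\{r/2<|u|<r,\ |z|<r'\}$. Each of its points can be joined to the latter by increasing $|u|$. Both requirements follow again.
\end{proof}

Fix a smooth function $\chi$ of $t$ with $\chi=0$ for $t\le2\delta$ and $\chi=1$ for $t\ge3\delta$, and regard it as a function on $C$. A step starting at $\pi\xi$, where $\xi\in C$, lifts to $M\times(-\delta,6\delta)$ starting at $\xi$. The endpoint of the lift depends only on the step, and $t$ changes by less than $\delta$ along the lift.

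\begin{prop}\label{pr:m}
There is a smooth real function $m$ on $\bigsqcup_{N\ge1}\cP_N$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item $m(\xi s\xi')=1$ if the lift of $s$ from $\xi$ ends at $\xi'$, and $m(\xi s\xi')=0$ otherwise.
\item $m=0$ on $\cB_N$ for $N\ge2$.
\item On $\cP_N$,
\begin{equation}\label{eq:dm}
dm=\sum_{0<i<N}\ \sum_{\eta\in C\cap\pi^{-1}(x_i)}m(\xi s_1\cdots s_i\eta)\,m(\eta s_{i+1}\cdots s_N\xi')\,d\chi(\eta).
\end{equation}
\item If $x=\pi\xi$, then $m(\xi[xx]s_1\cdots s_N\xi')=\chi(\xi)\,m(\xi s_1\cdots s_N\xi')$.
\end{enumerate}
\end{prop}

In~\eqref{eq:dm}, each $\eta$ is viewed locally as a function of $x_i$. Since $d\chi$ has compact support in $C$, the sum is finite and smooth. The right side contains neither $d\xi$ nor $d\xi'$, so $m$ is locally independent of the two endpoints.

\begin{proof}
Define $m$ on $\cP_1$ by (i). It is locally constant, which is (iii) for $N=1$. Let $N\ge2$, and suppose that $m$ is defined and satisfies (ii) and (iii) on chains with fewer than $N$ steps. Then the right side of~\eqref{eq:dm} is a well-defined one-form $\omega$ on $\cP_N$.

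We check that $\omega$ is closed. Write $\eta_0=\xi$ and $\eta_N=\xi'$, let $\eta_i$ range over $C\cap\pi^{-1}(x_i)$ for $0<i<N$, and put $m_{ij}=m(\eta_is_{i+1}\cdots s_j\eta_j)$. By the induction hypothesis,
\begin{align*}
d\omega&=\sum_{0<j<i<N}\ \sum_{\eta_i,\eta_j}m_{0j}m_{ji}m_{iN}\,d\chi(\eta_j)\wedge d\chi(\eta_i)\\
&\quad+\sum_{0<i<j<N}\ \sum_{\eta_i,\eta_j}m_{0i}m_{ij}m_{jN}\,d\chi(\eta_j)\wedge d\chi(\eta_i).
\end{align*}
The two sums cancel when $i$ and $j$ are interchanged in one of them.

Next, $\omega$ vanishes on $\cB_N$. Indeed, suppose $t(\xi)<\delta$. Then $m_{0i}=0$ for $i\ge2$ by (ii). If $m_{01}\ne0$, then $t(\eta_1)<2\delta$, so $d\chi(\eta_1)=0$. The case $t(\xi')<\delta$ is symmetric. Lemma~\ref{le:exact} now gives $m$ on $\cP_N$ satisfying (ii) and (iii).

We prove (iv) by induction on $N$, viewing both sides as functions on $\cP_N$. Differentiate the left side by~\eqref{eq:dm}. By (i), the vertex at the end of $[xx]$ contributes $m\,d\chi(\xi)$. By the induction hypothesis, the remaining vertices contribute $\chi(\xi)\,dm$. So the two sides have the same differential. The left side vanishes on $\cB_N$ by (ii), and so does the right side if $N\ge2$. If $N=1$, a chain in $\cB_1$ with $m\ne0$ has $t(\xi)<2\delta$, so $\chi(\xi)=0$. The uniqueness in Lemma~\ref{le:exact} finishes the proof.
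\end{proof}

\begin{remark}
To see the meaning of $m$, suppose that a filling containing $C$ as a collar is given, and extend $\chi$ by $1$ to its inner part. Then $m$ is the product of the values of $\chi$ at the intermediate vertices of the lifted chain if the chain lifts from $\xi$ to $\xi'$, and is zero otherwise. Equation~\eqref{eq:dm} is the Leibniz rule. We will not use this.
\end{remark}

\section{Construction of the filling}\label{se:fill}

For $x\in X$, let $\cQ_x$ be the manifold of words $q=s_1\cdots s_N\xi'$, $N\ge1$, where $s_1,\dots,s_N$ are consecutive steps starting at $x$, and $\xi'\in C$ lies over the endpoint of $s_N$. A point of the filling over $x$ will be recorded by a function on $\cQ_x$.

\begin{defi}\label{de:state}
A \emph{state} at $x$ is a smooth function $v:\cQ_x\to\mathbb R$ such that
\begin{enumerate}[\upshape(a)]
\item $\displaystyle dv=\sum_{0<i<N}\ \sum_{\eta\in C\cap\pi^{-1}(x_i)}v(s_1\cdots s_i\eta)\,m(\eta s_{i+1}\cdots s_N\xi')\,d\chi(\eta)$;
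\item $v(s_1\cdots s_N\xi')=0$ whenever $t(\xi')<\delta$;
\item $v([xx]q)=v(q)$ for all $q\in\cQ_x$.
\end{enumerate}
\end{defi}

Let $v$ be a state at $x$, and let $U$ be a small ball containing $x$. For $\eta\in C$ over a point $z\in U$, put
\[
c_v(\eta)=v([xz]\eta).
\]
By (a), the function $c_v$ is locally constant. For $y\in U$, define a function on $\cQ_y$ by
\[
(T_yv)(q)=v([xy]q).
\]
Note that $T_xv=v$ by (c).

\begin{lemma}\label{le:transport}
Let $D\subset U$ be a connected open set containing $x$ such that $c_v\,d\chi=0$ on $C\cap\pi^{-1}(D)$. Then for every $y\in D$, the function $T_yv$ is a state at $y$, and
\[
c_{T_yv}=c_v\quad\text{on }C\cap\pi^{-1}(U),\qquad T_zT_yv=T_zv\quad\text{for all }z\in U.
\]
\end{lemma}
\begin{proof}
Let $z\in U$, and let $q$ be either an element of $\cQ_z$ or a single point of $C$ over $z$. By (a), the differential of $y\mapsto v([xy][yz]q)$ is a linear combination of the forms $c_v(\eta)\,d\chi(\eta)$ with $\eta$ over $y$. So this function is constant on $D$. Evaluating it at $y=x$ and using (c), we obtain
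\[
(T_yv)([yz]q)=v([xz]q).
\]
This gives both identities, and the case $z=y$ gives (c) for $T_yv$. Properties (a) and (b) for $T_yv$ follow from those for $v$ by keeping $y$ fixed.
\end{proof}

Let $C_0=M\times[\delta,4\delta]$, and put
\[
S(v,U)=\{\eta\in C_0\cap\pi^{-1}(U):c_v(\eta)\ne0\}.
\]
Since $C_0$ is compact and $c_v$ is locally constant, $\pi(S(v,U))$ is closed in $U$. We call $v$ \emph{free} if $x\notin\pi(S(v,U))$. This condition does not depend on $U$. If $v$ is free, Lemma~\ref{le:transport} applies to the component $D$ of $U\setminus\pi(S(v,U))$ containing $x$, and $T_yv$ is free for all $y\in D$.

The collar provides states. For $\xi\in M\times(3\delta,5\delta)$, put
\[
v_\xi(q)=m(\xi q),\qquad q\in\cQ_{\pi\xi}.
\]
By Proposition~\ref{pr:m}, this is a state at $\pi\xi$. Over a sufficiently small ball about $\pi\xi$, the function $c_{v_\xi}$ is $1$ on the sheet of $C$ through $\xi$ and $0$ elsewhere. So $v_\xi$ determines $\xi$, and $v_\xi$ is free exactly when $t(\xi)>4\delta$. Also $c_{v_\xi}d\chi=0$ over this ball. If $\eta$ is close to $\xi$ and $y=\pi\eta$, then
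\begin{equation}\label{eq:collar}
T_yv_\xi=v_\eta .
\end{equation}
Indeed, $m$ is locally independent of the initial point of a chain, so Proposition~\ref{pr:m}(iv) gives $m(\xi[\pi\xi\ y]q)=m(\eta[yy]q)=m(\eta q)$.

Let $\cZ$ be the set of pairs $(x,v)$, where $v$ is a state at $x$ that is either free or equal to $v_\xi$ for some $\xi\in M\times(3\delta,4\delta]$. For $(x,v)\in\cZ$, the map
\[
y\longmapsto(y,T_yv)
\]
is a section of the projection $F:\cZ\to X$ on a neighborhood of $x$. By Lemma~\ref{le:transport}, two such sections that agree at a point agree near it. Their images therefore define a topology on $\cZ$ for which $F$ is a local homeomorphism. This topology is Hausdorff: if $v,v'$ are states at $x$ and the two sections agree at a nearby point $y$, then
\[
v=T_xT_yv=T_xT_yv'=v'.
\]
We give $\cZ$ the smooth structure and the metric pulled back by $F$.

By~\eqref{eq:collar}, the map $\xi\mapsto(\pi\xi,v_\xi)$ identifies $M\times(3\delta,5\delta)$ with an open subset of $\cZ$. The points of $\cZ$ that are not free are exactly those of $M\times(3\delta,4\delta]$. So the free points together with $M\times\{4\delta\}$ form a manifold with boundary $M\times\{4\delta\}$. Let $\Omega_1$ be its component containing the boundary. It remains to show that $\Omega_1$ is complete, and for this we use the following lemma.

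\begin{lemma}\label{le:incomplete}
Let $\Omega$ be a connected Riemannian $(n+1)$-manifold with compact nonempty boundary, and let $F:\Omega\to X$ be a local isometry. If $\Omega$ is incomplete, there is a unit speed geodesic $\sigma:[0,d)\to\Omega$, $0<d<\infty$, which starts normally at $\p\Omega$, stays in the interior afterwards, has no limit at $d$, and has the following property.

Let $\gamma:[0,d]\to X$ be the geodesic extending $F\circ\sigma$. Suppose that $\gamma_j\to\gamma$ in $C^1$, that $L(\gamma_j)<d$, and that $\gamma_j(0)=F(p_j)$ with $p_j\in\p\Omega$ and $p_j\to\sigma(0)$. Then for large $j$, the curve $\gamma_j$ lifts to $\Omega$ starting at $p_j$, and the lift lies in the interior on $(0,d]$. The lifts converge to $\sigma$ locally uniformly on $[0,d)$.
\end{lemma}
\begin{proof}
Let $\rho$ be the distance to $\p\Omega$, and let $d$ be the supremum of all $r$ for which $\{\rho\le r\}$ is compact. Then $0<d<\infty$. By local compactness, $\{\rho\le d\}$ is not compact. It is the closure of $\{\rho<d\}$, so there are points $z_j$ with $\rho(z_j)<d$ and no convergent subsequence. Necessarily $\rho(z_j)\to d$. Each $z_j$ is joined to $\p\Omega$ by a minimizing normal geodesic. A subsequence of these converges to a normal geodesic $\sigma$ on $[0,d)$ with $\rho(\sigma(s))=s$. If $\sigma$ had a limit at $d$, the corresponding $z_j$ would converge to it. So $\sigma$ has no limit.

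Fix $0<r\le d/4$. For large $j$, the curve $\gamma_j$ lifts on $[0,d-r]$ to a curve that is $C^1$ close to $\sigma$ and lies in the interior for positive time. At time $d-r$ this lift has $\rho>d/2$, while the rest of $\gamma_j$ has length less than $d/2$. As the lift is continued, it therefore stays away from $\p\Omega$. It also stays in the compact set $\{\rho\le L(\gamma_j)\}$. Hence it extends to $[0,d]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:index}]
\emph{Existence.} Suppose that $\Omega_1$ is incomplete, and take $\sigma,\gamma,d$ from Lemma~\ref{le:incomplete}. Let $U$ be a small ball about $x=\gamma(d)$, and choose $0<r<d$ with $\gamma([d-r,d])\subset U$. Write $\sigma(d-r)=(y,v)$, so that $v$ is free, and let $S=S(v,U)$. We claim:
\begin{itemize}
\item[($*$)] A path in $U$ starting at $y$ lifts to the interior of $\Omega_1$, starting at $(y,v)$, if and only if it avoids $\pi(S)$.
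\end{itemize}
If the path avoids $\pi(S)$, then $z\mapsto(z,T_zv)$ gives the lift. Conversely, suppose that a lift to the interior exists and that the path first meets $\pi(S)$ at $z=\pi\eta$, where $\eta\in S$. Let $(z,v')$ be the corresponding point of the lift. At a slightly earlier point $z'$ of the path, uniqueness of lifts gives $T_{z'}v'=T_{z'}v$. Applying Lemma~\ref{le:transport} to both $v'$ and $v$, we get $c_{v'}(\eta)=c_v(\eta)\ne0$. So $v'$ is not free, a contradiction. This proves ($*$).

By ($*$), $\gamma([d-r,d))$ avoids $\pi(S)$. Since $\sigma$ has no limit, $x=\pi\eta$ for some $\eta\in S$. The function $c_v$ is a nonzero constant near $\eta$. Hence $t(\eta)>\delta$ by Definition~\ref{de:state}(b), and all points of $C_0$ near $\eta$ belong to $S$. The lift of $\gamma$ to $C$ that ends at $\eta$ must therefore lie outside $C_0$ just before time $d$. It follows that $t(\eta)=4\delta$ and that $\gamma$ arrives from the side $t>4\delta$. Thus both endpoints of $\gamma$ lie on the parallel hypersurface $t=4\delta$.

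Suppose there are curves $\gamma_j\to\gamma$ in $C^1$ with $L(\gamma_j)<d$, whose endpoints lie on this hypersurface and converge in it to $\sigma(0)$ and $\eta$. By Lemma~\ref{le:incomplete}, $\gamma_j|_{[d-r,d]}$ lifts to the interior of $\Omega_1$, starting at a point that tends to $(y,v)$. Precede it by the short geodesic from $y$ to $\gamma_j(d-r)$. For large $j$, we obtain a path in $U$ that lifts to the interior from $(y,v)$ and ends in $\pi(S)$. This contradicts ($*$).

So $\gamma$ is a local minimum of length among curves with endpoints on this hypersurface. By the first variation formula, its final direction is $-\p_t$. Its initial direction is $\p_t$, so Lemma~\ref{le:parallel} produces shorter curves. This contradiction shows that $\Omega_1$ is complete. Attaching $M\times[0,4\delta]$ along $M\times\{4\delta\}$, with the map $\pi$, gives a filling of $M$.

\emph{Uniqueness.} Let $(\Omega,F)$ and $(\Omega',F')$ be fillings. Let $\Delta$ be the diagonal of $M\times M$. Let $P$ be the component containing $\Delta$ of
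\[
\Delta\cup\{(z,z')\in\operatorname{int}\Omega\times\operatorname{int}\Omega':F(z)=F'(z')\}.
\]
It is a manifold with boundary $\Delta$, and we give it the metric pulled back from $X$.

Suppose that $P$ is incomplete, and take $\sigma=(\sigma_1,\sigma_2)$ and $\gamma$ from Lemma~\ref{le:incomplete}. By completeness, $\sigma_1$ and $\sigma_2$ extend to $[0,d]$. They cannot both end at interior points, so we may assume $\sigma_1(d)\in\p\Omega$. Enlarge $\Omega$ by a thin exterior collar. A curve that is $C^1$ close to $\gamma$, with endpoints on $M$ near $\sigma_1(0)$ and $\sigma_1(d)$, lifts to the enlarged manifold near $\sigma_1$, and this lift ends on $\p\Omega$. If the curve were shorter than $d$, Lemma~\ref{le:incomplete} and uniqueness of lifts would make the lift end in $\operatorname{int}\Omega$. So $\gamma$ is locally minimizing, and it is an inner double normal of index zero. This is a contradiction.

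Hence $P$ is complete. Its projections to $\Omega$ and $\Omega'$ are local isometries that send boundary to boundary and interior to interior, so they are coverings. They have one sheet over $M$, so they are isometries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemma~\ref{le:frankel} and Theorem~\ref{th:index}, there is a unique filling $\Omega$. If it is not compact, it contains a normal geodesic ray $\gamma$ that starts at some $p\in M$ and realizes the distance to $M$. Let $V$ be a parallel unit normal field along $\gamma$. The second variation formula for the field $(1-s/T)V$ on $[0,T]$ gives
\begin{equation}\label{eq:ray}
A_p(V(0),V(0))+\int_0^T\Big(1-\frac sT\Big)^2\langle R(V,\gamma')\gamma',V\rangle\,ds\le\frac1T .
\end{equation}
Choose $V(0)$ to be a direction of largest principal curvature. Under either hypothesis, the left side stays above a positive constant as $T\to\infty$. This is impossible, so $\Omega$ is compact.
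\end{proof}

\section{Examples at the critical number of positive curvatures}\label{se:example}

\begin{ex}\label{ex:sharp}
Give $\mathbb{CP}^l$, $l\ge1$, the Fubini--Study metric of holomorphic sectional curvature $4$, and let $Q=\{z_0^2+\dots+z_l^2=0\}$. For $0<r<\pi/4$, the points at distance $r$ from $Q$ form a hypersurface $\Sigma$, which is a circle bundle over $Q$. With respect to the normal pointing toward $Q$, its principal curvatures are
\[
2\cot2r,\qquad\cot\Big(r+\frac\pi4\Big),\qquad\cot\Big(r-\frac\pi4\Big),
\]
with multiplicities $1$, $l-1$ and $l-1$ (see~\cite{CR}). Exactly $l$ of them are positive.

The affine quadric $\{z_0^2+\dots+z_l^2=1\}$ is a double cover of $\mathbb{CP}^l\setminus Q$, and a small loop around $Q$ has connected preimage. Let $M$ be a component of the preimage of $\Sigma$. It is an immersed hypersurface of dimension $n=2l-1$ with $(n+1)/2$ positive principal curvatures. Each circle fiber of $\Sigma$ in its image is doubly covered by a circle in $M$.

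Suppose that $M$ has a filling $(\Omega,F)$. Every point of $F(\p\Omega)$ is at distance $r$ from $Q$. So the inward normal geodesics of $\Omega$ exist up to time $r$ without returning to the boundary. Consider those that start on one of the doubly covering circles. Their endpoints vary continuously in a single fiber of $F$, which is discrete, so the endpoints all coincide. Two distinct points of this circle with the same image in $\Sigma$ then give two lifts of one geodesic with the same final point and different initial points. This is impossible, so $M$ has no filling.

The same argument applies to $M\times\mathbb S^1\to\mathbb{CP}^l\times\mathbb S^1$, which has dimension $n=2l$ and $n/2$ positive principal curvatures. Thus Theorem~\ref{th:main} fails in every dimension with $\lfloor(n+1)/2\rfloor$ positive principal curvatures. For $n=2l-1$, the proof of Lemma~\ref{le:frankel} shows that all inner double normals of $M$ have index at least $2l-n=1$. So the bound in Theorem~\ref{th:index} is also optimal.
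\end{ex}

\section{Pseudoconvex hypersurfaces in K\"ahler manifolds}\label{se:kahler}

Let $X$ be K\"ahler with complex structure $J$. We normalize the Levi form of $M$ as $A(v,v)+A(Jv,Jv)$, on the complex tangent space $TM\cap J(TM)$. If $V$ is orthogonal to $\gamma'$ and $J\gamma'$, then
\begin{equation}\label{eq:bisec}
\langle R(V,\gamma')\gamma',V\rangle+\langle R(JV,\gamma')\gamma',JV\rangle
\end{equation}
is the holomorphic bisectional curvature of $V$ and $\gamma'$.

\begin{proof}[Proof of Theorem~\ref{th:kahler}]
Let $\gamma$ be an inner double normal. The parallel fields orthogonal to $\gamma'$ and $J\gamma'$ form a complex vector space of dimension $l-1$. It is identified with the complex tangent spaces of $M$ at both ends of $\gamma$. Each of the two Levi forms is positive definite on a complex subspace of dimension at least $(l+1)/2$. So both are positive definite on some complex two-dimensional subspace $W$. By~\eqref{eq:I} and~\eqref{eq:bisec},
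\[
I(V)+I(JV)<0\qquad\text{for all nonzero }V\in W.
\]
Every real three-dimensional subspace of $W$ contains a complex line, so $I$ cannot be nonnegative on such a subspace. Since $W$ has real dimension four, $I$ has at least two negative eigenvalues on $W$. Theorem~\ref{th:index} now gives a unique filling.

If the filling is not compact, take a ray $\gamma$ as in the proof of Theorem~\ref{th:main}. Choose $V(0)$ to be a unit complex tangent vector on which the Levi form is positive. Adding~\eqref{eq:ray} for $V$ and for $JV$, and letting $T\to\infty$, gives a contradiction.
\end{proof}

\appendix
\section{Primitives of closed one-forms}\label{se:appendix}

The following lemma is an elementary case of the non-characteristic deformation argument of Kashiwara--Schapira~\cite[Proposition 2.7.2]{KS}. We prove it directly.

\begin{lemma}\label{le:primitive}
Let $Y$ be a Hausdorff manifold, $B\subset Y$ an open set, and $G:Y\to(0,\infty)$ a continuous function such that $\{G\le c\}\setminus B$ is compact for every $c$. Put $Y_c=B\cup\{G<c\}$. Suppose that for every $y\notin B$, with $c=G(y)$,
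\begin{enumerate}[\upshape(i)]
\item $y$ lies in the closure of $\{G<c\}$;
\item $y$ has a simply connected open neighborhood $U$ such that $U\cap Y_c$ is connected.
\end{enumerate}
Then every closed one-form $\omega$ on $Y$ that vanishes on $B$ has a unique primitive that vanishes on $B$.
\end{lemma}
\begin{proof}
Every component of $Y_c$ meets $B$. Otherwise $G$ would attain its minimum on that component, by the compactness assumption, and this contradicts (i). So on each $Y_c$, and hence on $Y$, there is at most one primitive vanishing on $B$.

Such a primitive exists on $Y_0=B$. Let $c$ be the supremum of the levels for which it exists, and suppose $c<\infty$. By uniqueness, the primitives at lower levels fit together to a primitive $h$ on $Y_c$. The set $L=\{G=c\}\setminus B$ is compact. Cover it by finitely many open sets $U_j'$ whose closures are compact subsets of neighborhoods $U_j$ as in (ii). On $U_j$ there is a primitive $h_j$ that equals $h$ on the connected set $U_j\cap Y_c$.

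The difference $h_j-h_k$ is locally constant. By (i), it vanishes at every point of $L\cap U_j\cap U_k$. Hence
\[
\bigcup_{j,k}\big\{z\in\overline{U_j'}\cap\overline{U_k'}:h_j(z)\ne h_k(z)\big\}
\]
is a closed set disjoint from $L$. Removing it from $\bigcup_jU_j'$ leaves an open neighborhood $O$ of $L$, on which the $h_j$ fit together and extend $h$. The compact sets $\{G\le c'\}\setminus(Y_c\cup O)$ decrease to the empty set as $c'\downarrow c$. So $Y_{c'}\subset Y_c\cup O$ for some $c'>c$, which contradicts the choice of $c$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CR} T. E. Cecil and P. J. Ryan, \emph{Focal sets and real hypersurfaces in complex projective space}, Trans. Amer. Math. Soc. \textbf{269} (1982), 481--499.

\bibitem{CELN} K. Cieliebak, T. Ekholm, J. Latschev, and L. Ng, \emph{Knot contact homology, string topology, and the cord algebra}, J. \'Ec. polytech. Math. \textbf{4} (2017), 661--780.

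\bibitem{E} J.-H. Eschenburg, \emph{Local convexity and nonnegative curvature---Gromov's proof of the sphere theorem}, Invent. Math. \textbf{84} (1986), 507--522.

\bibitem{F} T. Frankel, \emph{Manifolds with positive curvature}, Pacific J. Math. \textbf{11} (1961), 165--174.

\bibitem{G} M. Gromov, \emph{Sign and geometric meaning of curvature}, Rend. Sem. Mat. Fis. Milano \textbf{61} (1991), 9--123.

\bibitem{H} J. Hadamard, \emph{Sur certaines propri\'et\'es des trajectoires en dynamique}, J. Math. Pures Appl. (5) \textbf{3} (1897), 331--387.

\bibitem{HW} L.-H. Huang and D. Wu, \emph{Hypersurfaces with nonnegative scalar curvature}, J. Differential Geom. \textbf{95} (2013), 249--278.

\bibitem{HS} G. Huisken and C. Sinestrari, \emph{Mean curvature flow with surgeries of two-convex hypersurfaces}, Invent. Math. \textbf{175} (2009), 137--221.

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

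\bibitem{M} J. Milnor, \emph{Morse theory}, Ann. of Math. Studies 51, Princeton University Press, 1963.

\bibitem{Ng} L. Ng, \emph{Knot and braid invariants from contact homology II}, Geom. Topol. \textbf{9} (2005), 1603--1637.

\bibitem{Sha} J.-P. Sha, \emph{$p$-convex Riemannian manifolds}, Invent. Math. \textbf{83} (1986), 437--447.

\bibitem{Wu} H. Wu, \emph{Manifolds of partially positive curvature}, Indiana Univ. Math. J. \textbf{36} (1987), 525--548.

\bibitem{YYZ} S.-T. Yau, J. You, and H. Zhang, \emph{Immersed hypersurfaces with nonnegative first Newton transformation}, arXiv:2609.26665.

\end{thebibliography}

\end{document}
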